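\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\mcg}{Mod}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\newcommand{\C}{\mathcal{C}}
\newcommand{\pd}{\mathcal{P}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}[1]{\medskip\paragraph{{\bf #1}}}

\newtheorem{thm}{Theorem}
\newtheorem{main}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{qn}{Question}

\begin{document}

\title{Curve complexes and coarse embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C(S)$ be the complex of curves of a surface $S$ of complexity at least two. We show that every coarse embedding of $\C(S)$ into itself, and in particular every quasi-isometric embedding, is at bounded distance from a simplicial automorphism. More generally, we classify coarse embeddings between curve complexes whenever the complexity does not increase, which solves a problem of Rafi--Schleimer in that range. The rigidity is local. It is detected by finite sets of curves, and it yields a Liouville theorem for quasisymmetric embeddings of open sets of ending laminations.
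\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $S=S_{g,n}$ denote the connected orientable surface of genus $g$ with $n$ punctures, let $\xi(S)=3g-3+n$ be its \emph{complexity}, and let $\mcg(S)$ be its extended mapping class group. The \emph{complex of curves} $\C(S)$ has a vertex for each isotopy class of essential simple closed curves and a simplex for each collection of disjoint ones. We measure distance in its 1-skeleton. For a nondecreasing function $\rho:[0,\infty)\to[0,\infty)$, a map $\psi$ of metric spaces is a \emph{$\rho$-embedding} if
\[ d(\psi(a),\psi(b))\le\rho(d(a,b)) \quad\text{and}\quad d(a,b)\le\rho(d(\psi(a),\psi(b))) \]
for all $a$ and $b$. It is a \emph{coarse embedding} if it is a $\rho$-embedding for some $\rho$. Affine $\rho$ give the quasi-isometric embeddings.

\begin{qn}
Suppose that $2\le\xi(S')\le\xi(S)$. Must every coarse embedding $\C(S)\to\C(S')$ lie at bounded distance from a simplicial isomorphism?
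\end{qn}

Ivanov, Korkmaz, and Luo proved that $\mcg(S)\to\aut(\C(S))$ is onto when $\xi(S)\ge2$, except for $S_{1,2}$, where the image has index 5 \cite{iv,ko,luo}. This theorem has been extended in two directions. Irmak, Bell--Margalit, Behrstock--Margalit, and Shackleton removed the assumption of surjectivity, for maps which are simplicial \cite{ir1,bell,bma,sh}. Rafi--Schleimer removed the assumption that the map is simplicial, for maps which are coarsely surjective: every quasi-isometry of $\C(S)$ is close to an automorphism \cite{rs2}. They also posed the problem of classifying quasi-isometric embeddings between curve complexes \cite[Problem 1.1]{rs1}. To our knowledge, this has remained open even when $S'=S$.

We remove both assumptions, and show that the answer to the question is yes.

\begin{main}\label{main1}
Let $2\le\xi(S')\le\xi(S)$. Every coarse embedding $\C(S)\to\C(S')$ is at bounded distance from a simplicial isomorphism.
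\end{main}

The hypothesis cannot be relaxed to $\xi(S')\le\xi(S)+1$; see Section~\ref{cohopf}.

The complex $\C(S)$ is hyperbolic \cite{mm1}, and its boundary is the space $\EL(S)$ of ending laminations \cite{kl}, which we equip with a visual metric. Our second result is an analogue of Liouville's theorem on conformal maps.

\begin{main}\label{main2}
Let $2\le\xi(S')\le\xi(S)$, and let $U\subset\EL(S)$ be nonempty, open, and connected. Every quasisymmetric embedding $U\to\EL(S')$ is induced by a simplicial isomorphism $\C(S)\to\C(S')$.
\end{main}

Note that the image of $U$ is not assumed to be open.

\p{Finite rigid sets.} Aramayona--Leininger showed that $\C(S)$ is exhausted by finite subcomplexes on which every locally injective simplicial map is the restriction of an automorphism \cite{al}. Both main theorems come from a coarse counterpart of their result. For $\Omega\subset\mcg(S)$ and a set of curves $\Sigma$, write $\Omega\Sigma=\{xa: x\in\Omega,\ a\in\Sigma\}$, with the metric restricted from $\C(S)$.

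\begin{thm}\label{local}
Let $2\le\xi(S')\le\xi(S)$. For each $\rho$ there are a constant $D$ and a finite set $\Sigma$ of curves in $S$, meeting every $\mcg(S)$-orbit, with the following property. If $\Omega$ is a nonempty connected set of vertices in the Cayley graph of $\mcg(S)$, then every $\rho$-embedding $\Omega\Sigma\to\C(S')$ is within $D$ of the restriction of an isomorphism $\C(S)\to\C(S')$.
\end{thm}

Main Theorem~\ref{main1} is the case $\Omega=\mcg(S)$. Balls $\Omega$ give an exhaustion of $\C(S)$ by finite sets which are all rigid with the same constant.

\p{Regular maps.} To prove Theorem~\ref{local}, we lift the embedding to a map of mapping class groups, as Rafi--Schleimer do. Their lift of a quasi-isometry is a quasi-isometry, to which the rigidity theorem of Behrstock--Kleiner--Minsky--Mosher and Hamenst\"adt applies \cite{bkmm,ham}. Bowditch extended that theorem to quasi-isometric embeddings, apart from a few surfaces \cite{bo2}. However, without an inverse map the construction gives no lower bound on distances for the lift. What we can show is that the lift is \emph{regular} in the sense of Benjamini--Schramm--Tim\'ar \cite{bst}. A map of graphs is \emph{$K$-regular} if the images of adjacent vertices are at most $K$ apart and each vertex has at most $K$ preimages. We therefore need the following statement, which we prove in Sections~\ref{trees} and~\ref{regsec}.

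\begin{thm}\label{reg}
Let $2\le\xi(S')\le\xi(S)$. For each $K$ there is a finite, possibly empty, set $\Delta$ of isomorphisms $\C(S)\to\C(S')$ with the following property. For every $K$-regular map $f:\mcg(S)\to\mcg(S')$ there is an isomorphism $\phi:\C(S)\to\C(S')$ so that
\[ f(x)^{-1}\phi\, x\in\Delta\quad\text{for all }x\in\mcg(S). \]
\end{thm}

The idea is that, by a counting argument, a random flat in a product of free groups is almost undistorted in the pants graph of $S'$. For a product with as many factors as possible, dimension theory then prevents the image from moving parallel to itself. This forces $f$ to take Dehn twist directions to Dehn twist directions, and so to define a map on curves.

\p{Conventions.} Unless we say otherwise, $2\le\xi(S')\le\xi(S)$. We write $G=\mcg(S)$ and $G'=\mcg(S')$, with left-invariant word metrics. A \emph{multicurve} is a possibly empty simplex of the curve complex. Fix representatives $c_1,\dots,c_q$ for the $G$-orbits of curves. We take the finite symmetric generating set of $G$ to contain generators for the stabilizer of each $c_i$, and enough elements $s$ that every edge of $\C(S)$ is a translate of some $\{c_i,sc_j\}$. A constant is \emph{uniform} if it depends only on the surfaces, on $\rho$ or $K$, and on choices made before the map is given.

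\section{The coarse co-Hopf property}\label{cohopf}

A metric space is \emph{coarsely co-Hopfian} if every coarse embedding of it into itself has coarsely dense image. Main Theorem~\ref{main1} immediately gives:

\begin{cor}
Let $S$ and $S'$ be any surfaces of complexity at least $2$. Then $\C(S)$ is coarsely co-Hopfian. If $\C(S)$ coarsely embeds in $\C(S')$, then either $\xi(S)<\xi(S')$ or $\C(S)\cong\C(S')$. In particular, if each complex coarsely embeds in the other, then they are isomorphic.
\end{cor}

The only isomorphic pairs coming from distinct surfaces are $\C(S_{1,2})\cong\C(S_{0,5})$ and $\C(S_{2,0})\cong\C(S_{0,6})$; see \cite{luo,sh}.

Both restrictions on complexity are needed in Main Theorem~\ref{main1}. In complexity 1 the curve complex is taken to be the Farey graph, which is quasi-isometric to a regular tree of infinite valence. At the other end, adding a puncture gives an isometric embedding $\C(S_{g,0})\to\C(S_{g,1})$; see \cite{rs1}.

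\p{Related results.} Behrstock--Margalit completed the proof that finite index subgroups of $\mcg(S)$ are co-Hopfian when $\xi(S)\ge2$ \cite{bma}. Gurieva recently proved a co-Hopf theorem for measurable embeddings of mapping class groups \cite{gu}. Hagen--Sisto use products of trees to obstruct coarse embeddings between mapping class groups and their subgroups \cite{hs}. These results concern finitely generated groups. The curve complex is locally infinite, and in it the product regions on which such arguments depend have bounded diameter.

\section{Ending laminations}

An injective map $F$ of metric spaces is a \emph{quasisymmetric embedding} if there is a homeomorphism $\eta$ of $[0,\infty)$ so that, for all distinct $x,y,z$,
\[ \frac{d(F(x),F(y))}{d(F(x),F(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right). \]

\begin{proof}[Proof of Main Theorem~\ref{main2}, assuming Theorem~\ref{local}]
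Let $F$ be the embedding. Fix a base curve $o$, and let $X_U$ be the set of curves within distance 1 of a geodesic ray from $o$ to a point of $U$. As $U$ is connected, $F$ is a power quasisymmetry onto its image \cite{tv}. By Bonk--Schramm \cite[Theorems 7.4 and 8.2]{bs}, it extends to a quasi-isometric embedding $\psi:X_U\to\C(S')$ which takes rays converging to $\lambda\in U$ to quasigeodesics converging to $F(\lambda)$. Let $\Sigma$ be given by Theorem~\ref{local} for the constants of $\psi$. Let $X$ be the subgraph spanned by the curves whose $\diam(\Sigma)$-neighborhoods lie in $X_U$.

Every curve is within distance 1 of a geodesic ray from $o$ \cite[Lemma 3.2]{rs2}. Since $U$ is open, it follows that for each $\lambda\in U$, all curves having sufficiently large Gromov product with $\lambda$ lie in $X$. For large $t$, the rays to points sufficiently near $\lambda$ are uniformly close to each other at time $t$. From then on, their Gromov products with $\lambda$ are at least $t$, up to a fixed error. So the tails of all these rays lie in one component of $X$. As $U$ is connected, a single component $X_0$ contains a tail of every ray to $U$.

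Let $\Omega=\{x\in G: xc_i\in X_0\text{ for some }i\}$. By our choice of generators, $\Omega$ is connected. We may assume that $\Sigma$ contains the $c_i$, as the set constructed in Section~\ref{liftsec} does. Then $X_0\subset\Omega\Sigma\subset X_U$. By Theorem~\ref{local}, $\psi|_{X_0}$ is at bounded distance from an isomorphism, and this isomorphism induces $F$ on $U$.
\end{proof}

Gabai proved that $\EL(S)$ is connected and locally connected \cite{ga1}. Hence:

\begin{cor}
If a quasisymmetric embedding of a neighborhood of $\lambda\in\EL(S)$ into $\EL(S)$ takes $\lambda$ to $\lambda'$, then $\lambda$ and $\lambda'$ lie in the same orbit of $\aut(\C(S))$.
\end{cor}

\p{Related results.} Topologically the situation is very different. By work of Hensel--Przytycki and Gabai, $\EL(S_{0,n})$ is the N\"obeling space of dimension $n-4$ \cite{hp,ga2}. It is therefore homogeneous and has many proper self-embeddings. Merenkov constructed a Sierpi\'nski carpet all of whose quasisymmetric self-embeddings are onto \cite{me}.

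\section{Lifting to the mapping class group}\label{liftsec}

In this section we deduce Theorem~\ref{local} from Theorem~\ref{reg}.

\subsection{Subsurface projections.} A \emph{domain} of $S'$ is an essential connected subsurface, possibly $S'$ itself, which is an annulus about a curve or has complexity at least 1. A curve \emph{cuts} a domain $Y$ if its projection to $\C(Y)$ is nonempty. We fix a complete clean marking $\mu$ of $S'$ and let $y\in G'$ stand for $y\mu$. Both $d_Y$ and $\diam_Y$ denote the diameter of a union of projections to $\C(Y)$; for the annulus about $c$ we use the subscript $c$. We write $\pd(Y)$ for the pants graph of $Y$, and $d_\pd(y,y')$ for the distance in $\pd(S')$ between the bases of $y\mu$ and $y'\mu$. We use the following standard facts.

\begin{enumerate}
\item[(P1)] Projection to $\C(Y)$ is uniformly coarsely Lipschitz on $G'$, and also along any path in $\C(S')$ whose vertices all cut $Y$. If $Y$ is an annulus, $\C(Y)$ is uniformly quasi-isometric to $\Z$ \cite[Section 2]{mm2}.
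\item[(P2)] For each large threshold, $d(y,y')$ agrees, up to additive and multiplicative constants, with the sum of those $d_Y(y,y')$ which exceed the threshold. The same holds for $d_\pd$ if annuli are omitted \cite[Theorem 6.12 and Section 8]{mm2}.
\item[(P3)] For each nonannular domain $Z$, each $y\in G'$ determines a marking of $Z$ whose projections to all domains in $Z$ are uniformly close to those of $y$ \cite{be,bkmm}.
\item[(P4)] Any three elements of $G'$ have a \emph{centroid} in $G'$, whose projection to each $\C(Y)$ is uniformly close to all three sides of a geodesic triangle on their projections \cite{bm2}.
\item[(P5)] There is a constant $M$ so that, if $E\subset G'$ has $\diam_c(E)>M$ and $c$ cuts $Y$, then $d_Y(y,c)\le2\diam_Y(E)+M$ for all $y\in E$.
\end{enumerate}
Fact (P5) follows from Behrstock's inequality \cite{be} when $c$ crosses $\partial Y$, and from the bounded geodesic image theorem \cite[Theorem 3.1]{mm2} when $c$ lies in $Y$.

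\subsection{The lift.} Rafi--Schleimer deduced from Gabai's theorem that the complement of any ball in $\C(S)$ is connected \cite[Proposition 4.1]{rs2}; see also \cite{wr}. The idea of using detours around balls to bound projections is theirs. They apply it to boundary maps, which a coarse embedding need not have, so we use centroids instead.

\begin{prop}\label{lift}
For each $\rho$ there are a constant $K$, a finite set of curves $\Sigma_0$, and a curve $a_1\in\Sigma_0$ with the following property. For any set of curves $X$ and any $\rho$-embedding $\psi:X\to\C(S')$, there is a $K$-regular map
\[ f:\{x\in G: x\Sigma_0\subset X\}\to G' \]
with $d_{S'}(f(x),\psi(xa_1))\le K$ for all $x$ in its domain.
\end{prop}

\begin{proof}
Let $r=\rho(2\rho(1)+4)$. Choose curves $a_1,a_2,a_3$ at pairwise distance greater than $3r$, and let $\Sigma_2$ consist of these curves and their images under the generators of $G$. For each $a,b\in\Sigma_2$, choose a path from $a$ to $b$. For each vertex $z$ of this path which is farther than $r$ from both $a$ and $b$, choose also a \emph{detour} from $a$ to $b$ which avoids the closed $r$-ball about $z$. Let $\Sigma_1$ be the finite set of vertices of all these paths and detours.

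For each $a\in X$, choose $y(a)\in G'$ so that $y(a)^{-1}\psi(a)$ lies in a fixed finite set of curves. Then $d_Y(y(a),\psi(a))$ is uniformly bounded whenever $\psi(a)$ cuts $Y$. If $x\Sigma_1\subset X$, define $f(x)$ to be a centroid of $y(xa_1)$, $y(xa_2)$, and $y(xa_3)$. By (P4), $d_{S'}(f(x),\psi(xa_1))$ is uniformly bounded.

We first bound $d(f(x),f(xs))$ for a generator $s$. By (P2), it is enough to bound each $d_Y(f(x),f(xs))$, and the case $Y=S'$ follows from the previous paragraph. For a proper domain $Y$, fix a curve $e$ of $\partial Y$ and let
\[ B_Y=\{a\in X: d(\psi(a),e)\le\rho(1)+2\}. \]
This set has diameter at most $r$. Call a curve \emph{safe} if it is farther than $r$ from every point of $B_Y$.

Suppose that $a,b\in\Sigma_2$ and that $xa$ and $xb$ are safe. If the $x$-translate of the chosen path from $a$ to $b$ meets $B_Y$, say at $xz$, then the detour around $z$ is defined and its translate misses $B_Y$. In either case, $xa$ and $xb$ are joined in $X-B_Y$ by a path of uniformly bounded length. Apply $\psi$ and join consecutive images by geodesics. The resulting path stays at distance at least 2 from $e$, so all of its vertices cut $Y$. By (P1), $d_Y(y(xa),y(xb))$ is uniformly bounded.

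At least two of the curves $xa_i$ are safe. By (P4), the projection of $f(x)$ to $\C(Y)$ is then uniformly close to that of $y(xa_i)$ for a safe $xa_i$. Likewise, that of $f(xs)$ is close to that of $y(xsa_j)$ for a safe $xsa_j$. As $a_i,sa_j\in\Sigma_2$, we obtain the desired bound.

It remains to bound the fibers. Since $\psi$ is a $\rho$-embedding, there is a uniform $r_1$ so that $f(x)=f(x')$ implies $d(xa_1,x'a_1)\le r_1$. The action of $G$ on $\C(S)$ is acylindrical \cite{bo1}. So there are $w\in G$ and $N$ such that at most $N$ elements of $G$ move both $a_1$ and $wa_1$ by at most $r_1$. Let $\Sigma_0=\bigcup_{|u|\le|w|}u\Sigma_1$, and restrict $f$ to the set in the statement. As $x$ ranges over a fiber of this restriction, $f(xw)$ ranges over a ball of uniform radius in $G'$. If $x$ and $x'$ in the fiber satisfy $f(xw)=f(x'w)$, then $x^{-1}x'$ is one of the $N$ elements above. Thus the fibers have uniformly bounded size.
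\end{proof}

\subsection{Proof of Theorem~\ref{local}.} Take $K$, $\Sigma_0$, and $a_1$ from Proposition~\ref{lift}, and take $\Delta$ from Theorem~\ref{reg}.

A nontrivial $\theta\in\aut(\C(S))$ has infinitely many conjugates under $G$. Otherwise it would commute with a nonzero power of each Dehn twist $T_c$. It would then preserve the star of $c$, which is the fixed set of that power, and so it would fix $c$. We can therefore choose $m\ge1$ so that, for each nontrivial $\theta\in\Delta^{-1}\Delta$, some $u\in G$ with $|u|<m$ has $u^{-1}\theta u\notin\Delta^{-1}\Delta$.

Next, there is an $m'\ge m$ so that every $K$-regular map $f$ from the $m'$-ball about a point $x\in G$ to $G'$ admits an isomorphism $\phi_x$ with
\begin{equation}\label{near}
f(y)^{-1}\phi_x\,y\in\Delta\quad\text{whenever }d(x,y)\le m.
\end{equation}
Indeed, by translating we may assume $x=1$ and $f(1)=1$. Balls in $G$ and $G'$ are finite, so counterexamples with $m'\to\infty$ would subconverge pointwise to a $K$-regular map contradicting Theorem~\ref{reg}.

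Let $\Sigma$ consist of the $c_i$ and the sets $u\Sigma_0$ with $|u|\le m'$. Given a $\rho$-embedding $\psi$ of $\Omega\Sigma$, its lift $f$ is defined on the $m'$-neighborhood of $\Omega$. So each $x\in\Omega$ has a $\phi_x$ satisfying (\ref{near}). If $x,x'\in\Omega$ are adjacent, then $\theta=x^{-1}\phi_x^{-1}\phi_{x'}x$ satisfies $u^{-1}\theta u\in\Delta^{-1}\Delta$ for all $|u|<m$, and hence is trivial. Since $\Omega$ is connected, all $\phi_x$ are equal to one isomorphism $\phi$.

Finally, let $x\in\Omega$ and $a\in\Sigma$. The curve $f(x)^{-1}\phi(xa)$ lies in the finite set $\Delta\Sigma$. So in $\C(S')$ the curve $\phi(xa)$ is uniformly close to $f(x)$, hence to $\psi(xa_1)$, and hence to $\psi(xa)$. \qed

\section{Products of free groups}\label{trees}

This section prepares for the proof of Theorem~\ref{reg}. The principle that exponential growth produces undistorted directions is used by Hume--Sisto and Bensaid \cite{hus,ben}. Products of trees in pants graphs were studied by Bowditch \cite{bo3}, and the first part of Proposition~\ref{parallel} is close to the results of Hagen--Sisto \cite{hs}.

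\subsection{Counting.} We first show that few mapping classes make little progress in the pants graph.

\begin{lem}\label{count}
For each $\delta>0$ there is a $C_\delta$ so that, for all $r,m\ge0$,
\[ \#\{y\in G': |y|\le r,\ d_\pd(1,y)\le m\}\le C_\delta^{m+1}e^{\delta r}. \]
\end{lem}

\begin{proof}
Let $C$ denote constants depending only on $S'$. Resolving a hierarchy from $\mu$ to $y\mu$ gives a sequence of at most $Cr+C$ markings, with consecutive terms at most $C$ apart \cite[Lemma 5.5 and Theorem 6.10]{mm2}. The base changes only at moves along nonannular geodesics, and there are at most $Cm+C$ of these \cite[Section 8]{mm2}.

Cut the sequence into stretches with constant base. A marking with given base is determined up to boundedly many choices by $\xi(S')$ twisting numbers. So, given its first marking, a stretch of $t$ steps together with the following step has at most $C(1+t)^{\xi(S')}$ possible endpoints. The lengths of the stretches sum to at most $Cr+C$. For any $\eta>0$, the number of possibilities for $y\mu$ is therefore at most
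\[ e^{\eta(Cr+C)}\sum_{j\le Cm+C}\Big(\sum_{t\ge0}C(1+t)^{\xi(S')}e^{-\eta t}\Big)^j. \]
The inner sum converges and the stabilizer of $\mu$ is finite, so taking $\eta=\delta/C$ proves the lemma.
\end{proof}

Let $H_k$ be the product of $k$ free groups of rank 3, with the maximum of the word metrics, and let $B(R)$ be its $R$-ball about 1. A map $h$ from $H_k$, or from $B(R)$, to a metric space is \emph{$L$-spread}, where $L\ge3$, if it is $L$-Lipschitz and
\[ \#\{v: d(u,v)\le r,\ d(h(u),h(v))\le m\}\le L^{m+1}e^{r/10} \]
for all $u$ and all $r,m\ge0$. Postcomposing with a quasi-isometric embedding preserves this condition, with a new constant depending only on $L$ and the quasi-isometry constants. Taking $\delta$ small in Lemma~\ref{count} gives:

\begin{lem}\label{spread}
Fix a subgroup $H_k<G$. If $f:G\to G'$ is $K$-regular and $x\in G$, then the map $h_x:H_k\to\pd(S')$ taking $u$ to the base of $f(xu)\mu$ is $L$-spread for a uniform $L$.
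\end{lem}

\subsection{Random tripods.} Let $\tau_N$ be the vertex set of the tripod with three legs of length $N$. In each factor of $H_k$, choose three positive words of length $N$, one starting with each generator, with all remaining letters independent and uniformly random. The prefixes of these words define a random isometric embedding $\iota:\tau_N^k\to B(N)$, which takes the center to 1.

\begin{lem}\label{random}
Let $h$ be $L$-spread on $B(N)$, and let $\epsilon=1/(10\log L)$. With probability tending to $1$ as $N\to\infty$, uniformly in $h$,
\[ d(h\iota(u),h\iota(v))\ge\epsilon\, d(u,v)\quad\text{whenever }d(u,v)\ge N^{1/4}. \]
\end{lem}

\begin{proof}
Let $d(u,v)=t$, and consider a coordinate in which this distance is attained. After possibly exchanging $u$ and $v$, that coordinate of $\iota(v)$ involves at least $t/2-1$ random letters on which $\iota(u)$ does not depend. So, conditioned on $\iota(u)$, no value of $\iota(v)$ has probability greater than $3^{1-t/2}$. At most $L^{\epsilon t+1}e^{t/10}=Le^{t/5}$ values violate the inequality. It therefore fails for this pair with probability at most $3Le^{-t/3}$, and there are at most $(3N+1)^{2k}$ pairs.
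\end{proof}

\subsection{Parallel maps.} Set $k(Z)=\lfloor(\xi(Z)+1)/2\rfloor$. Define the \emph{rank} of a product $\pd(Z_1)\times\dots\times\pd(Z_p)$ to be $\sum k(Z_j)$. Pants graphs are quasi-isometric to Weil--Petersson metrics \cite{br}, which are CAT(0) \cite{wo}. Behrstock--Minsky proved that compact subsets of asymptotic cones of $\pd(Z)$ have covering dimension at most $k(Z)$ \cite{bm1}. So each asymptotic cone of a product of pants graphs is bilipschitz to a CAT(0) space in which compact sets have dimension at most the rank.

The next argument is of a type familiar from the work of Kleiner--Leeb \cite{kle}.

\begin{lem}\label{flats}
Let $V$ be a CAT(0) space whose compact subsets have dimension at most $k$. Two bilipschitz embeddings $F,F':\R^k\to V$ at finite distance from each other have the same image.
\end{lem}

\begin{proof}
Suppose, say, that $F(0)\notin F'(\R^k)$. Let $B$ be a closed ball about 0 and let $J:B\times[0,1]\to V$ be the geodesic homotopy from $F$ to $F'$. If $B$ is large, the compact set $J(\partial B\times[0,1])\cup F'(B)$ misses $F(0)$, and hence misses $F(b)$ for a small closed ball $b$ about 0.

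Define a continuous map $\pi$ from $J(\partial(B\times[0,1]))$ to the $k$-sphere $b/\partial b$ by using $F^{-1}$ on $F(b)$ and collapsing everything else to the basepoint. Then $\pi J$ has degree $\pm1$ on $\partial(B\times[0,1])$. But the image of $J$ is compact of dimension at most $k$, so $\pi$ extends over it \cite[Theorem VI.4]{hw}. Thus the degree is 0, a contradiction.
\end{proof}

\begin{prop}\label{parallel}
Let $X$ be a product of pants graphs, and fix $L$.
\begin{enumerate}
\item If the rank of $X$ is less than $k$, then for some $R$ there is no $L$-spread map $B(R)\to X$.
\item If the rank of $X$ is at most $k$, then there is a $D$ so that any two $L$-spread maps $H_k\to X$ at finite distance from each other are within distance $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau$ be the union of three rays with a common endpoint, and let $o$ be the center of $\tau^k$. Suppose we have $L$-spread maps $h_j:B(N_j)\to X$ with $N_j\to\infty$. Choose $\iota_j$ as in Lemma~\ref{random} and divide all metrics by $\sqrt{N_j}$. The ultralimit of the maps $h_j\iota_j$ is a bilipschitz embedding of $\tau^k$ into the asymptotic cone of $X$ based at $(h_j(1))$. So the rank is at least $k$, proving (1).

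If (2) fails, there are pairs $h_j,h_j'$ whose distances $\lambda_j=\sup_u d(h_j(u),h'_j(u))$ are finite and tend to infinity. After translating in $H_k$, we have $d(h_j(1),h_j'(1))\ge\lambda_j/2$. Take $N_j=\lceil\lambda_j^2\rceil$, and use Lemma~\ref{random} to choose one $\iota_j$ which works for both maps. In the limit we get bilipschitz embeddings $F$ and $F'$ of $\tau^k$ into the same cone, at finite distance, with $F(o)\ne F'(o)$.

Let $\ell_1,\ell_2,\ell_3$ be the three lines in $\tau$. By Lemma~\ref{flats}, $F(\ell_i^k)=F'(\ell_i^k)$ for each $i$. The three flats $\ell_i^k$ intersect exactly in $o$, and both maps are injective. So $F(o)=F'(o)$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{reg}}\label{regsec}

Throughout this section, $f:G\to G'$ is a $K$-regular map, $\xi=\xi(S)$, $k=k(S)$, and $l=\xi-k\ge1$. Uniform constants never depend on $f$ or on the point $x\in G$.

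We first treat multicurves which cut $S$ into as many pieces of positive complexity as possible, and then pass to single curves. Gurieva, building on work of Kida, proceeds in the same order in the measurable setting \cite{gu}.

\p{Good multicurves.} For a multicurve $\alpha$ in $S$, let $A_\alpha\cong\Z^{|\alpha|}$ be the group generated by the Dehn twists about its curves. Define
\[ \phi(\alpha)=\{c:\diam_c f(A_\alpha)=\infty\}. \]
The coset $xA_\alpha=A_{x\alpha}x$ is at finite Hausdorff distance from $A_{x\alpha}$. So $\phi(x\alpha)$ is also the set of curves $c$ with $\diam_cf(xA_\alpha)=\infty$.

A set $E\subset G'$ is \emph{$D$-carried} by a multicurve $\beta$ if $\diam_Y(E)\le D$ for every domain $Y$ other than the annuli about the curves of $\beta$. A set carried by two multicurves is carried by their intersection. By (P1) and (P2), if $E$ is $D$-carried by $\beta$ and has diameter at most $r$, then
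\begin{equation}\label{growth}
\#E\le C(D)(1+r)^{|\beta|}.
\end{equation}
Since $f$ is regular, any multicurve $\beta$ carrying $f(xA_\alpha)$ thus has $|\beta|\ge|\alpha|$. If equality holds, no curve of $\beta$ can be omitted, and so $\beta=\phi(x\alpha)$.

We call $\alpha$ \emph{good} if there is a uniform $D$ so that each $f(xA_\alpha)$ is $D$-carried by a multicurve with at most $|\alpha|$ curves. That multicurve is then $\phi(x\alpha)$, and it has exactly $|\alpha|$ curves. Our goal is to show that every curve is good.

\begin{lem}\label{stab}
Let $\alpha$ be good, and suppose that $c\in\phi(x\alpha)$ cuts $Y$. Then $d_Y(f(xt),c)$ is uniformly bounded over all $t\in G$ with $t\alpha=\alpha$.
\end{lem}

\begin{proof}
The set $f(xtA_\alpha)$ is uniformly carried by $\phi(xt\alpha)=\phi(x\alpha)$. So it has uniformly bounded projection to $Y$ and unbounded projection to $c$. Apply (P5).
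\end{proof}

\begin{lem}\label{facets}
Suppose that $\alpha$ is good and that $\alpha-a$ is good for each $a\in\alpha$. Then each $a\in\alpha$ is good, $a\mapsto\phi(xa)$ is a bijection $\alpha\to\phi(x\alpha)$, and $\phi(x(\alpha-a))=\phi(x\alpha)-\phi(xa)$.
\end{lem}

\begin{proof}
We have $\phi(x(\alpha-a))=\phi(x\alpha)-a^*$ for a single curve $a^*$. Suppose that $a^*=b^*$ with $a\ne b$. Then $f(xA_{\alpha-a})$ and all the sets $f(xtA_{\alpha-b})$ with $t\in A_{\alpha-a}$ have uniformly bounded projections to $a^*$. So $f(xA_\alpha)$ has bounded projection to $a^*$, which is false. Hence $a\mapsto a^*$ is a bijection. Now $f(xA_a)$ is uniformly carried by $\phi(x\alpha)$ and by each $\phi(x\alpha)-b^*$ with $b\ne a$, and therefore by $a^*$.
\end{proof}

\p{Pants decompositions.} Cut $g$ one-holed tori from $S$ and choose a nonseparating curve in each. What remains is a sphere with $g+n$ holes, counting punctures. Order these holes, and choose disjoint curves $z_j$, for $2\le j\le g+n-2$, so that $z_j$ encloses the first $j$ of them. The nonseparating curves, the boundaries of the tori, and the $z_j$ form a pants decomposition $P$. (For $S_{2,0}$, the two boundaries coincide.) As the ordering varies, every topological type of curve occurs in some such $P$.

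Fix one such $P$. Let $\gamma$ consist of the $g$ nonseparating curves and the $z_j$ with $j$ even, and let $\sigma=P-\gamma$. Then $|\gamma|=k$ and $|\sigma|=l$. No two curves of $\gamma$ are neighbors in the adjacency graph of $P$ \cite{bma,sh}; that is, no two lie on a common pair of pants. So $S-\sigma$ has $k$ components of complexity 1. Choosing a free group of rank 3 supported in each, we obtain a subgroup $H_k<G$ which commutes with $A_\sigma$.

\begin{lem}\label{sigma}
The multicurve $\sigma$ is good, and $\xi(S')=\xi$. Every component of $S'-\phi(x\sigma)$ has complexity at most $1$.
\end{lem}

\begin{proof}
Let $t\in A_\sigma$. Since $t$ commutes with $H_k$, the maps $h_x$ and $h_{xt}$ of Lemma~\ref{spread} are at finite distance. As $k(S')\le k$, Proposition~\ref{parallel}(2) bounds $d_\pd(f(x),f(xt))$ uniformly. So there is a uniform $D_1$ with
\begin{equation}\label{nonann}
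\diam_Yf(xA_\sigma)\le D_1\quad\text{for all $x$ and all nonannular $Y$.}
\end{equation}

Let $R$ be a uniform constant, to be specified below. For $u\in B(R)$, the sets $f(xuA_\sigma)$ and $f(xA_\sigma)$ are at Hausdorff distance bounded in terms of $R$. So there is an $N=N(R)$ such that every curve in
\[ \Gamma=\{c:\diam_cf(xA_\sigma)>N\} \]
satisfies $\diam_cf(xuA_\sigma)>M$ for all $u\in B(R)$. By (P5) and (\ref{nonann}), for every nonannular $Y$ cut by a curve of $\Gamma$,
\[ \diam_Yf(xB(R))\le4D_1+2M. \]

Let $Z_1,\dots,Z_p$ be the components of positive complexity of the complement of the subsurface filled by $\Gamma$. A nonannular domain cut by no curve of $\Gamma$ lies in some $Z_j$. By (P2) and (P3), projection to $\prod\pd(Z_j)$ is therefore a quasi-isometric embedding of $(f(xB(R)),d_\pd)$, with constants independent of $R$. This gives an $L$-spread map $B(R)\to\prod\pd(Z_j)$ with $L$ uniform and independent of $R$. Only finitely many products can occur, up to isometry. So by Proposition~\ref{parallel}(1) we can fix $R$ to force $\sum k(Z_j)\ge k$.

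Suppose the subsurface filled by $\Gamma$ has a nonannular component $Z_0$. It takes at least $p$ curves to separate $Z_0,\dots,Z_p$ from one another, and so
\[ \xi(S')+1\ge\sum_{j=0}^p(\xi(Z_j)+1)\ge2+2k>\xi+1, \]
which is impossible. Thus $\Gamma$ is a multicurve. It uniformly carries $f(xA_\sigma)$, so $|\Gamma|\ge l$. Hence
\[ k\le\sum_{j=1}^p k(Z_j)\le\sum_{j=1}^p\xi(Z_j)=\xi(S')-|\Gamma|\le\xi-l=k. \]
Equality holds throughout, so $\xi(S')=\xi$, $|\Gamma|=l$, and each $\xi(Z_j)=1$.
\end{proof}

\begin{lem}\label{move}
Let $x\in G$ and $s'\in\phi(x\sigma)$. There is a $v\in G$ of uniformly bounded length which commutes with $A_\gamma$ and satisfies $s'\notin\phi(xv\sigma)$.
\end{lem}

\begin{proof}
Let $s\in\sigma$. Fix a curve $b$ which crosses $s$ and no other curve of $P$, and set $v_i=T_s^iT_b$. These elements commute with $A_{P-s}$. The curves $v_i(s)$ are distinct, so the cosets $v_iA_\sigma$ are disjoint.

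Suppose that $\phi(xv_i\sigma)=\phi(x\sigma)$ for $1\le i\le N$. Each $f(xv_iA_\sigma)$ is then uniformly carried by $\phi(x\sigma)$, and contains a point within $K|T_b|$ of $f(xT_s^i)\in f(xA_\sigma)$. So the union of these sets is carried by $\phi(x\sigma)$, with a uniform constant independent of $N$. Consider the $N(2r+1)^l$ points $xv_it$, where $t\in A_\sigma$ has all exponents in $[-r,r]$. Applying (\ref{growth}) to their image gives
\[ N(2r+1)^l\le C(1+r+N)^l \]
with $C$ uniform. Letting $r\to\infty$ shows that $N\le C$.

So for each $s\in\sigma$ there is an element $v_s$, of uniformly bounded length and commuting with $A_{P-s}$, such that $\phi(xv_s\sigma)\ne\phi(x\sigma)$. The set $f(xA_{\sigma-s})$ is uniformly close to $f(xv_sA_{\sigma-s})$. It is thus uniformly carried by $\phi(x\sigma)\cap\phi(xv_s\sigma)$, which has at most $l-1$ curves. Hence $\sigma-s$ is good, and this intersection is $\phi(x(\sigma-s))$. By Lemma~\ref{facets}, we have $s'=\phi(xs)$ for some $s\in\sigma$, and then $s'\notin\phi(xv_s\sigma)$.
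\end{proof}

\begin{lem}\label{pants}
The pants decomposition $P$ is good.
\end{lem}

\begin{proof}
Let $\sigma'=\phi(x\sigma)$ and $E=f(xA_\gamma)$. By Lemma~\ref{stab}, $E$ has uniformly bounded projection to each domain cut by a curve of $\sigma'$. The remaining domains are the annuli about $\sigma'$, the components $Z$ of $S'-\sigma'$ of complexity 1, and the annuli inside these components.

Given such a $Z$, apply Lemma~\ref{move} to a boundary curve $s'$ of $Z$, obtaining $v$. Some curve $e\in\phi(xv\sigma)$ cuts $Z$. Otherwise $Z$ would lie in a component of $S'-\phi(xv\sigma)$ and, by Lemma~\ref{sigma}, would equal it; this would put $s'$ in $\phi(xv\sigma)$. Now $E$ is uniformly close to $f(xvA_\gamma)$. By Lemma~\ref{stab}, it has uniformly bounded projection to every domain cut by $e$. Since any two curves of $Z$ fill $Z$, these domains include all but at most one of the annuli inside $Z$, as well as $Z$ itself.

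Thus $E$ is uniformly carried by a multicurve $P'\supset\sigma'$. Each $f(xtA_\sigma)$ with $t\in A_\gamma$ meets $E$ and is uniformly carried by $\sigma'$. So $f(xA_P)$ is uniformly carried by $P'$, and $|P'|\le\xi$.
\end{proof}

\begin{lem}\label{curves}
Every curve in $S$ is good.
\end{lem}

\begin{proof}
Translates of good curves are good, since $xA_{wc}=xwA_cw^{-1}$. By Lemmas~\ref{facets} and~\ref{pants}, it is then enough to show that $P-c$ is good for each $c\in P$. Choose a free group $H_1$ of rank 3 supported in the component of $S-(P-c)$ containing $c$, and let $B(R)$ now denote a ball in $H_1$.

Given $R$, there is an $N=N(R)$ so that, for any curve $e$, the inequality $\diam_ef(xA_{P-c})>N$ implies $\diam_ef(xuA_{P-c})>M$ for all $u\in B(R)$. Suppose the first inequality holds for every $e\in\phi(xP)$. Every nonannular domain is cut by some such $e$. As $P$ is good, the sets $f(xuA_{P-c})$ have uniformly bounded nonannular projections. So by (P5) and (P2), the $d_\pd$-diameter of $f(xB(R))$ is at most a uniform $m$ which is independent of $R$. Lemma~\ref{spread} then gives $3^R\le L^{m+1}e^{R/10}$.

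Fix $R$ so large that this is false. Then some $e\in\phi(xP)$ has $\diam_ef(xA_{P-c})\le N$, and $f(xA_{P-c})$ is uniformly carried by $\phi(xP)-e$.
\end{proof}

\p{The induced map on curves.} By Lemma~\ref{curves}, $\phi$ takes each curve in $S$ to a single curve in $S'$.

\begin{lem}\label{edges}
$\phi$ takes edges of $\C(S)$ to edges of $\C(S')$.
\end{lem}

\begin{proof}
Let $a$ and $b$ be distinct and disjoint. If $\phi(a)$ crossed $\phi(b)$, then Lemma~\ref{stab}, applied to $\alpha=a$, would bound the projection of $f(A_b)$ to $\phi(b)$. If $\phi(a)=\phi(b)$, then this curve would carry $f(A_a)$ and all the sets $f(tA_b)$ with $t\in A_a$, with a common constant. It would then carry $f(A_{\{a,b\}})$, contradicting (\ref{growth}).
\end{proof}

Irmak proved that every edge-preserving self-map of $\C(S_{0,5})$ is an automorphism \cite{ir2}. In most cases the next lemma follows from her work or from that of Hern\'andez Hern\'andez \cite{he1,he2}. We reduce to $S_{0,5}$ in order to cover all pairs of surfaces at once.

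\begin{lem}\label{iso}
$\phi$ is an isomorphism $\C(S)\to\C(S')$.
\end{lem}

\begin{proof}
Let $\alpha$ be a multicurve with $m=\xi-|\alpha|\ge1$. We show that $\phi$ maps the link of $\alpha$ isomorphically to the link of the image simplex. The lemma is the case $\alpha=\emptyset$. Each link is the join of the curve complexes of the complementary components, where a component of complexity 1 contributes an infinite discrete set. Since $\xi(S')=\xi$, the complexities of these components sum to $m$ on both sides.

Suppose first that $m=2$ and that $S-\alpha$ has a component of complexity 2. The source link is isomorphic to $\C(S_{0,5})$, and so contains a pentagon. The target link is then not bipartite, so it too is isomorphic to $\C(S_{0,5})$, and Irmak's theorem applies. The case $m=1$ follows, since each such link is the link of a vertex in a link of the type just treated.

In the remaining cases, by induction on $m$, the map of links is an isomorphism on the link of each vertex. It is therefore a covering map of connected complexes. If $m=2$, the source is a complete bipartite graph, and any two vertices lie in a common star; so the covering is injective. If $m\ge3$, the target is simply connected. Indeed, it is either the join of a connected complex with a nonempty one, or the curve complex of a surface of complexity at least 3, which is simply connected by Harer's theorem \cite{har}.
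\end{proof}

We can now finish. Fix a finite set $\Lambda$ of curves which fills $S$. For $a\in\Lambda$ and $x\in G$, let $e=f(x)^{-1}\phi(xa)$. By Lemma~\ref{stab}, $d_Y(\mu,e)$ is uniformly bounded for all $Y$ cut by $e$. Using (P3) on the complement of $e$, and choosing the transversal to $e$ to match $\mu$, we extend $e$ to a marking all of whose projections are uniformly close to those of $\mu$. By (P2), $e$ lies in a finite set independent of $f$ and $x$.

So there are only finitely many possibilities for the restriction of the isomorphism $f(x)^{-1}\phi\,x$ to $\Lambda$. The pointwise stabilizer of $\Lambda$ in $\aut(\C(S))$ is finite, because $\Lambda$ fills and the image of $G$ has finite index. Hence these isomorphisms lie in a finite set $\Delta$ depending only on $K$, $S$, and $S'$. This proves Theorem~\ref{reg}, and with it Theorem~\ref{local} and both main theorems.

\p{Remarks.} Proposition~\ref{lift} does not use the inequality $\xi(S')\le\xi(S)$. So any obstruction to regular maps between mapping class groups also obstructs coarse embeddings between the curve complexes. We do not classify the embeddings when $\xi(S')>\xi(S)$; there, coverings and puncturing give many examples \cite{rs1}.

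The proof of Proposition~\ref{lift} does use that the curves which fail to cut a proper domain form a bounded set. The analogous statement is false for pants decompositions, and our argument does not decide whether pants graphs are coarsely co-Hopfian.

\end{document}
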